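\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{claim}[proposition]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{question}[proposition]{Question}
\numberwithin{equation}{section}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\F{\mathcal{F}}
\def\W{\mathcal{W}}
\def\A{\mathcal{A}}
\def\Pd{\mathcal{P}_d}
\def\e{\varepsilon}
\def\loc{\mathrm{loc}}

\begin{document}
\title{\bf Smooth rigidity from center Lyapunov exponents for Anosov diffeomorphisms on 3-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $h$ be a conjugacy between two accessible $C^\infty$ partially hyperbolic Anosov diffeomorphisms on $\TT^3$ with contracting center. Suppose that $h$ matches the center Lyapunov exponents of periodic points or, equivalently, preserves the strong stable foliation. We prove that $h$ is $C^\infty$ along the two-dimensional stable leaves, and that it is a $C^\infty$ diffeomorphism unless both unstable bundles are $C^\infty$. No exception is needed for volume preserving pairs, or near a linear automorphism. Thus, on an open and dense set, one of the three periodic exponents is a complete invariant of smooth conjugacy. We also prove a $C^1$ version for accessible volume preserving partially hyperbolic diffeomorphisms on any closed $3$-manifold, provided that their center exponents do not have opposite signs.
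\end{abstract}

\section{Introduction}

A diffeomorphism of a closed manifold is \textit{Anosov} if the tangent bundle is the sum of two invariant subbundles, one uniformly contracted and the other uniformly expanded. On a torus, such a map is topologically conjugate to its linearization \cite{Fr,Ma}. The smooth classification is much finer, since the Lyapunov exponents of every periodic orbit are invariants of $C^1$ conjugacy. On $\TT^2$ these invariants are complete \cite{Ll}. The maps of $\TT^3$ considered here have three distinct exponents at each periodic orbit. We show that, as a rule, the middle one is already a complete invariant.

All dynamical systems in this paper are $C^\infty$, and $M$ is a closed connected $3$-manifold.

\begin{definition}
A diffeomorphism $f:M\to M$ is \textit{partially hyperbolic} if $TM$ is the sum of three continuous invariant line bundles $E^s_f,E^c_f,E^u_f$ such that, for some Riemannian metric and at every point,
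$$\|Df|_{E^s_f}\|<\min\{1,\|Df|_{E^c_f}\|\}\le\max\{1,\|Df|_{E^c_f}\|\}<\|Df|_{E^u_f}\|.$$
\end{definition}

The bundles $E^s_f$ and $E^u_f$ are tangent to invariant foliations $\F^s_f$ and $\F^u_f$. The map $f$ is \textit{accessible} if any two points are joined by a finite chain of arcs in leaves of these two foliations. It is \textit{dynamically coherent} if $E^s_f\oplus E^c_f$ and $E^c_f\oplus E^u_f$ are tangent to invariant foliations $\F^{cs}_f$ and $\F^{cu}_f$. These then intersect in the center foliation $\F^c_f$.

Let $\A$ be the set of partially hyperbolic diffeomorphisms of $\TT^3$ with $\|Df|_{E^c_f}\|<1$, endowed with the $C^\infty$ topology. Each $f\in\A$ is Anosov, with stable foliation $\F^{cs}_f$ and \textit{strong stable foliation} $\F^s_f$. The case of an expanding center is covered by taking inverses. Two conjugate maps in $\A$ have the same \textit{center periodic data} if corresponding periodic points have equal center exponents. Strong stable and unstable periodic data are defined likewise.

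By the work of Gogolev and Guysinsky \cite{GG} and its converse, due to Yu and Gu \cite[Theorem 1.2 and Remark 1.4]{YG}, a conjugacy $h$ matches the center periodic data if and only if it preserves the strong stable foliation. In that case $h$ is $C^1$ along the center. Gan and Shi \cite[Theorem 5.1]{GS} proved that $f\in\A$ is accessible if and only if its center periodic data differ from those of its linearization. These results give no regularity of $h$ in the other two directions. Our main theorem provides it.

\begin{theorem}\label{thm Anosov}
Let $f,g\in\A$ be conjugate via a homeomorphism $h$, and let $f$ be accessible. Assume that $f$ and $g$ have the same center periodic data or, equivalently, that $h$ preserves the strong stable foliation. Then:
\begin{enumerate}
\item $h$ is uniformly $C^\infty$ along $\F^{cs}_f$. In particular, the strong stable periodic data coincide.
\item $h$ is a $C^\infty$ diffeomorphism, unless both $E^u_f$ and $E^u_g$ are $C^\infty$ bundles.
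\item $h$ is a $C^\infty$ diffeomorphism whenever $f$ and $g$ are volume preserving, or have the same unstable periodic data.
\end{enumerate}
\end{theorem}

Here \textit{uniformly $C^\infty$ along a foliation} means that all leafwise derivatives exist and are continuous on the manifold. \textit{Volume preserving} refers to some smooth volume, which may be different for $f$ and $g$.

Call $f\in\A$ \textit{center rigid} if every conjugacy from $f$ to a map in $\A$ that matches the center periodic data is a $C^\infty$ diffeomorphism. The conditions in Theorem \ref{thm Anosov} describe this property exactly.

\begin{corollary}\label{cor}
A map $f\in\A$ is center rigid if and only if $f$ is accessible and $E^u_f$ is not $C^\infty$. The center rigid maps form an open and dense subset of $\A$. Every automorphism $A\in\A$ has a neighborhood in which all accessible maps are center rigid.
\end{corollary}

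\begin{remark}
Earlier results on the smoothness of $h$ assume more data. If all three exponents match and $f,g$ are $C^1$-close to an automorphism $A\in\A$, then $h$ is $C^{1+\text{H\"older}}$ \cite{GG}, and it is $C^\infty$ when $g=A$ \cite{Go}. Gogolev and Rodriguez Hertz \cite[Theorem 1.5]{GRH1} obtained a $C^\infty$ conjugacy from the stable and unstable Jacobians, on an open and dense subset of a neighborhood of $A$, under a pinching condition on $A$. The $C^\infty$ statement for all nearby pairs with the same periodic data is \cite[Problem 1.6]{GRH1}, which is listed as open in \cite{MP}. Theorem \ref{thm Anosov} contains the accessible case of that problem, with no closeness or pinching assumption.
\end{remark}

Our method does not require uniform hyperbolicity. Following \cite{YG}, a conjugacy between dynamically coherent maps is \textit{full} if it preserves $\F^s$, $\F^c$ and $\F^u$. Yu and Gu showed that a full conjugacy between accessible maps is $C^1$ along the center. For a volume preserving $f$, let $\lambda^c(f)$ be the average of $\log\|Df|_{E^c_f}\|$ with respect to the invariant volume.

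\begin{theorem}\label{thm ph}
Let $f,g:M\to M$ be volume preserving, dynamically coherent, partially hyperbolic diffeomorphisms. Assume that $f$ is accessible and that $h$ is a full conjugacy from $f$ to $g$. If $\lambda^c(f)\lambda^c(g)\ge0$, then $h$ is a $C^1$ diffeomorphism, uniformly $C^\infty$ along $\F^s_f$ and $\F^u_f$. If $\lambda^c(f)<0<\lambda^c(g)$, the same holds unless both $E^s_f$ and $E^u_g$ are Lipschitz.
\end{theorem}

The model for this statement is the theorem of Gogolev and Rodriguez Hertz \cite{GRH2} that a conjugacy between volume preserving Anosov flows on $3$-manifolds is smooth, except for constant roof suspensions. Time-one maps of such flows have $\lambda^c=0$. See \cite{GLRH} for dissipative flows, and \cite{LXZ} for the rigidity caused by Lipschitz regularity of $E^s\oplus E^u$. We do not know whether the exceptional cases of our two theorems occur; see Question \ref{question}.

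Both proofs use the gap by which a quadrilateral with sides in $\F^s$ and $\F^u$ fails to close up. This is the analogue of the temporal distance function of a flow. It plays the role of the matching functions of \cite{GRH1}, and its infinitesimal version is related to the templates of \cite{TZ,GLRH}. It need not be differentiable. Instead of differentiating it, we bound it by an absolutely continuous measure of one side, both for $f$ and for $g$. If $h$ were singular, all gaps would then vanish. In the remaining directions, a mismatch of exponents produces very good smooth approximations of an invariant bundle, and these force the bundle to be smooth.

\section{Smoothness of the conjugacy in the accessible case}

This section contains the tools common to both theorems, followed by the proof of Theorem \ref{thm ph}. Throughout, $f,g:M\to M$ are dynamically coherent and accessible, and $h\circ f=g\circ h$ is a full conjugacy. For $n\in\ZZ$ put
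$$s_n(p)=\|Df^n|_{E^s_f(p)}\|,\qquad \bar s_n(p)=\|Dg^n|_{E^s_g(h(p))}\|,$$
and define $c_n,\bar c_n,u_n,\bar u_n$ in the same way. Two positive functions are \textit{cohomologous} if their ratio is $(w\circ f)/w$ for a continuous $w>0$. We write $D^\sigma h$ for the norm of the derivative of $h$ along $\F^\sigma_f$, where it exists. A \textit{$\sigma$-arc} is a compact arc $I$ in a leaf of $\F^\sigma$, and $|I|$ is its length. The symbols $\lesssim$ and $\asymp$ denote inequality and equality up to bounded factors.

We use the following standard facts \cite{HPS,PSW,BW}. The invariant bundles are H\"older. The foliations $\F^s,\F^u$ have uniformly $C^\infty$ leaves, are absolutely continuous and have H\"older holonomies. We let $\alpha\in(0,1)$ be a common H\"older exponent. Inside the leaves of $\F^{cs}$ and $\F^{cu}$, their local holonomies between center leaves are uniformly $C^1$. Finally, bounded distortion and the uniform continuity of $h^{\pm1}$ give, for an $s$-arc $I\ni p$ and $n\ge0$,
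\begin{equation}\label{eq distortion}
|f^{-n}I|\asymp1\quad\Longrightarrow\quad |I|\asymp 1/s_{-n}(p),\qquad |hI|\asymp1/\bar s_{-n}(p).
\end{equation}

\begin{proposition}[{\cite[Theorem 1.5]{YG}}]\label{prop YG}
The maps $h$ and $h^{-1}$ are $C^1$ along the center foliations. Hence $D^ch$ is continuous and positive, and $c_1,\bar c_1$ are cohomologous.
\end{proposition}

We shall be in one of two situations. Either $f$ preserves a volume, which we call $\mu$, or $f\in\A$ and $\mu$ is the SRB measure of $f^{-1}$. In both cases $\mu$ is ergodic \cite{BW,Bo}, has full support, and has conditional measures on $\F^s_f$ equivalent to arc length $d\ell$. The next proposition is a form of a well-known argument of de la Llave \cite{Ll}. It also holds for $\F^u_f$, with $\mu$ the volume or the SRB measure of $f$.

\begin{proposition}\label{prop dichotomy}
If $s_1$ and $\bar s_1$ are not cohomologous, then $D^sh=0$ $\mu$-almost everywhere. If they are cohomologous, then $h$ is uniformly $C^\infty$ along $\F^s_f$ and $D^sh>0$.
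\end{proposition}

\begin{proof}
As $h$ is monotone on leaves, $D^sh$ exists $\mu$-a.e. It satisfies $(D^sh\circ f)\,s_1=\bar s_1\,D^sh$, so it is zero a.e.\ or positive a.e. Suppose it is positive. If $\mu$ is a volume, then $s_1$ and $\bar s_1$ are cohomologous by \cite[Theorem A]{Wi}: over an accessible, center bunched, volume preserving map, a measurable solution of a cohomological equation with H\"older data agrees a.e.\ with a continuous one. (Center bunching is automatic here.) If $f\in\A$, choose $p$ with dense backward orbit and $D^sh(p)>0$. By \eqref{eq distortion}, $s_{-n}(p)\asymp\bar s_{-n}(p)$. So the Birkhoff sums of $\log(\bar s_1/s_1)$ are uniformly bounded, and the Liv\v sic theorem applies.

Now let $\bar s_1/s_1=(w\circ f)/w$. By \eqref{eq distortion}, $h$ is bi-Lipschitz along $\F^s_f$. The invariant function $D^sh/w$ is a.e.\ a positive constant, which we may take to be $1$. Thus $|hI|=\int_Iw\,d\ell$ for the $s$-arcs through a dense set of points, hence for all $s$-arcs, and $D^sh=w$ everywhere. When $d(f^np,f^nq)\to0$ exponentially, put
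$$\rho_p(q)=\lim_{n\to\infty}s_n(q)/s_n(p),$$
and let $\bar\rho$ be the same function for $g$. Iterating the equation for $w$ gives
\begin{equation}\label{eq affine}
\bar\rho_{h(p)}(h(q))\,D^sh(q)=D^sh(p)\,\rho_p(q).
\end{equation}
So $h$ is affine in the parameters $\int\rho_p\,d\ell$ and $\int\bar\rho_{h(p)}\,d\ell$. These are uniformly $C^\infty$ on local leaves, because $\log s_1$ is uniformly $C^\infty$ along $\F^s_f$ and $f$ contracts the leaves, and likewise for $g$.
\end{proof}

We now define the gap. Let $I=[p,y]$ be a short $s$-arc and $J=[p,x]$ a short $u$-arc. The points
$$a=\F^u_\loc(y)\cap\F^{cs}_\loc(x),\qquad b=\F^s_\loc(x)\cap\F^{cu}_\loc(y)$$
lie on one local center leaf. The \textit{quadrilateral} spanned by $I$ and $J$ consists of the sides $I,J,[y,a],[x,b]$ and the center arc $[a,b]$. Its \textit{gap} is $\Delta_f(I,J)=|[a,b]|$. Fix a small $\e_0\in(0,1)$ such that this makes sense, for $f$ and for $g$, when $|I|,|J|\le\e_0$. Then fix $\e\ll\e_0$ such that quadrilaterals with $|I|,|J|\le\e$, and their images under $h$, are much smaller than $\e_0$. By Proposition \ref{prop YG},
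\begin{equation}\label{eq match}
\Delta_f(I,J)\asymp\Delta_g(hI,hJ).
\end{equation}

The \textit{adapted chart} at $q$ is $\exp_q$ composed with a linear map sending the standard basis to unit vectors of $E^s(q),E^c(q),E^u(q)$. In the adapted charts at $q$ and $f(q)$,
$$Df(q')={\rm diag}(\pm s_1,\pm c_1,\pm u_1)(q)+O(d(q,q')).$$
For $q'$ near $q$, write $E^s(q')=\RR(1,\pm\theta^c,\pm\theta^u)$ in the chart at $q$, with slopes $\theta^\sigma=\theta^\sigma(q,q')\in[0,1]$. The invariance of $E^s$ yields
\begin{equation}\label{eq slope}
\theta^\sigma(q,q')\le\frac{s_1(q)}{\sigma_1(q)}\,\theta^\sigma(fq,fq')+C\,d(q,q'),\qquad\sigma=c,u.
\end{equation}

\begin{proposition}\label{prop gap}
Put $\kappa_j=s_{-j}u_{-j}/c_{-j}$, and let $n(I)$ be the largest $n$ with $|f^{-n}I|\le\e_0$. Then
$$\Delta_f(I,J)\ \lesssim\ |I|\sum_{j=0}^{n(I)}\kappa_j(p)\ \asymp\ \int_I\sum_{j=0}^{n(I)}\kappa_j\,d\ell .$$
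\end{proposition}

\begin{proof}
The second relation is bounded distortion. For the first, let $n=n(I)$ and evaluate all cocycles at $p$. For $0\le j\le n$, the image $Q_j$ of the quadrilateral under $f^{-j}$ is the quadrilateral spanned by $f^{-j}I$ and $f^{-j}J$. By transversality, its five arcs have length $\lesssim d_j:=\max\{u_{-j},|I|s_{-j}\}$. Note that $d_0\asymp d_n\asymp1$ and $\sum_jd_j^\alpha\lesssim1$.

Let $k\le n$ be the last index with $u_{-k}\ge|I|s_{-k}$. Then $d_j=u_{-j}$ for $j\le k$, and $d_j\asymp|I|s_{-j}$ for $j\ge k$. Let $\omega$ and $\omega'$ be the largest center slopes of $E^s$ and of $E^u$ on $Q_k$, in the adapted chart at $f^{-k}p$. Iterating \eqref{eq slope} from $Q_0$ to $Q_k$, we get
$$\omega\lesssim\frac{c_{-k}}{s_{-k}}\sum_{j=0}^k\frac{s_{-j}}{c_{-j}}\,d_j=\frac{c_{-k}}{s_{-k}}\sum_{j=0}^k\kappa_j.$$
The same inequality for $f^{-1}$, iterated from $Q_n$ to $Q_k$, gives
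$$\omega'\lesssim\frac{c_{-k}}{u_{-k}}\sum_{j=k}^n\frac{u_{-j}}{c_{-j}}\,d_j\asymp\frac{c_{-k}}{s_{-k}}\sum_{j=k}^n\kappa_j.$$
Along the four sides of $Q_k$ the center coordinate changes by $\lesssim d_k(\omega+\omega')$. So the center arc of $Q_k$ has length $\lesssim|I|c_{-k}\sum_{j\le n}\kappa_j$. Since $\sum_j d_j^\alpha\lesssim1$, the map $f^k$ multiplies this length by a factor $\asymp1/c_{-k}$.
\end{proof}

\begin{proposition}\label{prop singular}
Suppose that all small quadrilaterals of $f$ and of $g$ satisfy
$$\Delta_f(I,J)\lesssim\int_IW\,d\ell,\qquad\Delta_g(I',J')\lesssim\int_{I'}\bar W\,d\ell,$$
where $W,\bar W\ge0$ are integrable on every $s$-arc of $f$ and of $g$, respectively. Then $s_1$ and $\bar s_1$ are cohomologous. The same holds with the roles of the $s$-side and the $u$-side exchanged.
\end{proposition}

\begin{proof}
If all small gaps were zero, the strong foliations would be jointly integrable and $f$ would not be accessible \cite{HHU}. So $\Delta_f>0$ on a nonempty open set of pairs with $|I|,|J|<\e$. Suppose that $s_1$ and $\bar s_1$ are not cohomologous. By Proposition \ref{prop dichotomy} and the properties of $\mu$, we can choose such a pair $I=[p,y]$, $J=[p,x]$ with $D^sh=0$ almost everywhere on $I$. The image under $h$ of the set $\{D^sh=0\}\cap I$ has zero length. Hence the finite measures on $I$ given by
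$$\nu(B)=\int_BW\,d\ell,\qquad\bar\nu(B)=\int_{hB}\bar W\,d\ell$$
are mutually singular.

Cut $I$ into arcs $I_i=[y_i,y_{i+1}]$. Put $x_i=\F^u_\loc(y_i)\cap\F^{cs}_\loc(x)$ and $J_i=[y_i,x_i]$. The center arc of $(I_i,J_i)$ joins $\F^s_\loc(x_i)$ to $x_{i+1}$. Project these arcs along $\F^s$, inside $\F^{cs}_\loc(x)$, to the center leaf of $a$. They form a chain from $b$ to $a$, and the projections are uniformly Lipschitz. Using \eqref{eq match}, we obtain
$$\Delta_f(I,J)\lesssim\sum_i\Delta_f(I_i,J_i)\lesssim\sum_i\min\{\nu(I_i),\bar\nu(I_i)\}.$$
Given $\delta>0$, choose disjoint compact sets $K,\bar K\subset I$ with $\nu(I\setminus K)<\delta$ and $\bar\nu(I\setminus\bar K)<\delta$. If the partition is fine enough, each $I_i$ misses $K$ or $\bar K$, so the last sum is at most $2\delta$. Thus $\Delta_f(I,J)=0$, a contradiction.
\end{proof}

We also need two regularity criteria. The first is the usual interpolation argument.

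\begin{proposition}\label{prop interpolation}
Let $v_n$ be $C^\infty$ maps from a closed ball to a Euclidean space. Assume that $\|v_n-v\|_{C^0}\lesssim e^{-\eta n}$ and $\|v_n\|_{C^r}\le C_re^{Ln}$ for all $r$, where $\eta,L>0$ do not depend on $r$. Then $v$ is $C^\infty$.
\end{proposition}

\begin{proof}
For $k<r$ we have $\|v_{n+1}-v_n\|_{C^k}\le C_{k,r}\,e^{-\eta n(1-k/r)}e^{Lnk/r}$. For fixed $k$ and large $r$ this is summable in $n$.
\end{proof}

\begin{proposition}\label{prop uniform}
Let $F$ be a diffeomorphism of $M$, and let $\W$ be an invariant foliation with uniformly $C^\infty$ leaves and $\|DF|_{T\W}\|\le\tau<1$. Let $E\subset TM$ be an invariant $\alpha$-H\"older subbundle. Fix a small $\delta>0$, and let $N_k(p)\in[0,\infty]$ be the $C^k$ norm of $E$ on the $\delta$-ball of $\W(p)$ centered at $p$. For every large $k$ there is $C_k$ such that
\begin{equation}\label{eq LY}
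N_k(p)\le\tfrac12N_k(Fp)+C_k\qquad\text{for all }p.
\end{equation}
Consequently, if for each $k$ the points with $\liminf_{n\to\infty}N_k(F^np)<\infty$ are dense, then $E$ is uniformly $C^\infty$ along $\W$, with $N_k\le 2C_k$ for large $k$.
\end{proposition}

\begin{proof}
Embed the Grassmann bundle of $M$ in a Euclidean space, and extend the action of $DF^{-1}$ on it to a smooth compactly supported map $G$. Then $E=G\circ E\circ F$. Assume $N=N_k(Fp)<\infty$, and differentiate this identity covariantly along $\W$ up to order $k$.

The only term containing $\nabla^kE$ is at most $\|DG\|\tau^kN$, which is at most $N/4$ for large $k$. Every other term is bounded by a constant times a product $\prod_i\|\nabla^{j_i}E\|$ with $1\le j_i<k$ and $\sum_i j_i\le k$. Interpolation between $C^\alpha$ and $C^k$ gives $\|\nabla^jE\|\lesssim(1+N)^{(j-\alpha)/(k-\alpha)}$. In each product the exponents add up to less than $1$. So these terms contribute at most $N/4+C_k$, which proves \eqref{eq LY}.

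Iterating \eqref{eq LY} gives $N_k\le2C_k$ on a dense set. The last assertion follows from the continuity of $E$ and the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm ph}]
Since $f$ and $g$ preserve volumes, $s_1c_1u_1$ and $\bar s_1\bar c_1\bar u_1$ are cohomologous to $1$. By Proposition \ref{prop YG}, $s_1,\bar s_1$ are cohomologous if and only if $u_1,\bar u_1$ are. In that case, Propositions \ref{prop YG} and \ref{prop dichotomy} show that $h$ has continuous nonzero derivatives along all three foliations, and is uniformly $C^\infty$ along the strong ones. Any two nearby points are joined by three arcs in these foliations, of total length comparable to their distance. So $h$ is a $C^1$ diffeomorphism, and we are done.

Assume from now on that neither pair is cohomologous. This assumption is unchanged if we exchange $f$ and $g$, or reverse time. We shall prove:
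\begin{enumerate}
\item[(a)] if $\lambda^c(f)\le0$, then $E^s_f$ is Lipschitz;
\item[(b)] $E^s_f$ and $E^s_g$ are not both Lipschitz.
\end{enumerate}
These imply the theorem. If $\lambda^c(f)\lambda^c(g)\ge0$, we may reverse time so that both exponents are nonpositive, and then (a), applied to $f$ and to $g$, contradicts (b). If $\lambda^c(f)<0<\lambda^c(g)$, we apply (a) to $f$ and to $g^{-1}$.

For (b), note that a Lipschitz line field has Lipschitz holonomies. So if $E^s_f$ is Lipschitz, every small quadrilateral satisfies $\Delta_f(I,J)\lesssim d(y,b)\lesssim|J|$. If the same holds for $g$, then Proposition \ref{prop singular}, applied to the $u$-sides with $W=\bar W=1$, shows that $u_1$ and $\bar u_1$ are cohomologous. This proves (b).

For (a), let $\lambda^c(f)\le0$. Write $\lambda^\sigma=\int\log\sigma_1\,d\mu$ and $\bar\lambda^\sigma=\int\log\bar\sigma_1\,d\mu$, where $\mu$ is the normalized volume of $f$. The first step is a standard use of entropy; compare \cite{SY}.

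\begin{claim}\label{claim exponent}
We have $\bar\lambda^s<\lambda^s$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim exponent}]
The numbers $\bar\lambda^\sigma$ are the exponents of $(g,h_*\mu)$, and $\bar\lambda^c=\lambda^c\le0$. By Pesin's formula for $f$, the entropy of $h_*\mu$ is $\lambda^u$. Ruelle's inequality for $g$ gives $\lambda^u\le\bar\lambda^u$. By \cite{LY}, equality would make the conditional measures of $h_*\mu$ on $\F^u_g$ absolutely continuous. This is impossible, since $D^uh=0$ $\mu$-a.e. So $\lambda^u<\bar\lambda^u$, and both triples of exponents have sum zero.
\end{proof}

\begin{claim}\label{claim su}
The bundle $E^s_f\oplus E^u_f$ is uniformly $C^\infty$ along $\F^u_f$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim su}]
Fix a point $p$ that is Birkhoff generic for $(f^{-1},\mu)$. In this proof, constants may depend on $p$, and $\eta>0$ may decrease from line to line. Let $I_n=[p,y_n]$ be nested $s$-arcs with $|f^{-n}I_n|=\e$, and put $\ell_n=|I_n|$. By \eqref{eq distortion},
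$$\ell_n=e^{\lambda^sn+o(n)},\qquad|hI_n|=e^{\bar\lambda^sn+o(n)},\qquad n(hI_n)=n+O(1).$$
The weight $\kappa_j$ of $g$ at $h(p)$ is $\asymp c_{-j}(p)^{-2}=e^{2\lambda^cj+o(j)}\le e^{o(j)}$. So Proposition \ref{prop gap} for $g$, together with \eqref{eq match} and Claim \ref{claim exponent}, gives
\begin{equation}\label{eq small gap}
\Delta_f(I_n,J)\lesssim\ell_ne^{-\eta n}
\end{equation}
uniformly over the $u$-arcs $J=[p,x]$ with $|J|\le\e$. Let $a_n,b_n$ be the corners of this quadrilateral.

Take smooth coordinates $(t,\xi)\in\RR\times\RR^2$ in which $\F^u_\loc(p)=\{\xi=0\}$. Let $e^s$ be the local unit vector field in $E^s_f$ pointing from $p$ into $I_n$. We first show that, uniformly in $x$,
\begin{equation}\label{eq side}
b_n-x=\ell_n\big(R(x)e^s(x)+O(e^{-\eta n})\big),\qquad R(x)=\lim_{k\to\infty}\frac{s_{-k}(p)}{s_{-k}(x)}>0.
\end{equation}
Choose $0<\beta<L$ with $e^{-L}\le s_1\le e^{-\beta}$ and $u_1\ge e^\beta$. Let $k=\lfloor(1-\delta)n\rfloor$, where $\delta>0$ satisfies $L\delta<\alpha\beta(1-\delta)$. Then $e^{-L\delta n}\lesssim|f^{-k}I_n|\lesssim e^{-\beta\delta n}$. Since $\F^s$ has H\"older holonomies, the endpoints of $f^{-k}[x,b_n]$ are within $O(e^{-\alpha\beta k})$ of those of $f^{-k}I_n$. So the chords of these two arcs agree up to an exponentially small relative error. As the arcs are exponentially short, they point the same way and the ratio of their lengths is $1+O(e^{-\eta n})$. For the same reason, $f^k$ multiplies their lengths by $1/s_{-k}(x)$ and $1/s_{-k}(p)$, up to factors $1+O(e^{-\eta n})$. The limit defining $R$ converges exponentially fast, and \eqref{eq side} follows.

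By \eqref{eq small gap}, formula \eqref{eq side} also holds for $a_n$. Write $\F^u_\loc(y_n)$ as a graph $\xi=\gamma_n(t)$. The maps $\gamma_n$ are bounded in every $C^r$ norm. If $x=(t,0)$, then $a_n=(t_n,\gamma_n(t_n))$ with $t_n=t+O(\ell_n)$. Between $t$ and $t_n$ the graph is $O(\ell_n)$-close to $x$, so there $\gamma_n'=O(\ell_n^\alpha)$ by the H\"older continuity of $E^u_f$. Therefore
$$\gamma_n(t)/\ell_n=R(x)\,\pi(e^s(x))+O(e^{-\eta n}),$$
where $\pi$ is the projection to the $\xi$-plane. Proposition \ref{prop interpolation} shows that $R\,\pi(e^s)$ is a $C^\infty$ function of $t$. This vector and $\partial_t$ span $E^s_f\oplus E^u_f$.

So $E^s_f\oplus E^u_f$ is $C^\infty$ on the unstable $\e$-ball of almost every point. By Poincar\'e recurrence, Proposition \ref{prop uniform} applies with $F=f^{-1}$ and $\W=\F^u_f$.
\end{proof}

\begin{claim}\label{claim Lipschitz}
The bundle $E^s_f$ is Lipschitz.
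\end{claim}

\begin{proof}[Proof of Claim \ref{claim Lipschitz}]
It suffices to check this along each of the three foliations, and along $\F^s_f$ it is clear. Let $\Gamma=[q,q']$ be a short $\sigma$-arc with $\sigma\in\{c,u\}$. Let $\theta$ be either of the slopes $\theta^c,\theta^u$ if $\sigma=c$, and let $\theta=\theta^u$ if $\sigma=u$. In each case \eqref{eq slope} holds for $\theta$ with the factor $s_1/\sigma_1$.

Choose $\eta>0$ with $(1+\eta)\max s_1<1$. There is $\delta>0$ such that $|f^k\Gamma|\le(1+\eta)^k\sigma_k(q)|\Gamma|$ up to the first time $N\le\infty$ at which this length exceeds $\delta$. Slopes are bounded and $s_k/\sigma_k\to0$, so iterating \eqref{eq slope} gives
$$\theta(q,q')\lesssim\sum_{k\le N}\frac{s_k(q)}{\sigma_k(q)}|f^k\Gamma|\le|\Gamma|\sum_{k\ge0}(1+\eta)^ks_k(q)\lesssim|\Gamma|.$$
(For $\sigma=c$, compare \cite{PSW04}.) It remains to bound $\theta^c$ when $\sigma=u$. By Claim \ref{claim su}, the plane $(E^s_f\oplus E^u_f)(q')$ is $O(|\Gamma|)$-close to the coordinate plane $(E^s_f\oplus E^u_f)(q)$. Hence $\theta^c(q,q')\lesssim|\Gamma|$.
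\end{proof}

This proves (a), and with it the theorem.
\end{proof}

\section{Smooth rigidity on $3$-torus}

We now prove Theorem \ref{thm Anosov} and Corollary \ref{cor}, and close with a question. Maps in $\A$ are dynamically coherent, and every conjugacy between them preserves $\F^c$, $\F^u$ and $\F^{cs}$; see \cite{Po} and \cite[Remark 3.2]{YG}. So the conjugacy in Theorem \ref{thm Anosov} is full.

Write $\W=\F^{cs}_f$. Its leaves are dense, uniformly $C^\infty$ planes, and we choose a metric with $\|Df|_{T\W}\|<1$. Since $\W$ has codimension one, its local holonomies are uniformly $C^{1+\alpha}$ for some $\alpha>0$. By the $C^r$ section theorem, $E^s_f$ is uniformly $C^\infty$ along $\W$; see \cite{HPS} for both facts. The three bundles are orientable. In proving Theorem \ref{thm Anosov} we pass to squares, and assume that $f$, $g$ and $h$ preserve their orientations.

\begin{proposition}[\cite{Jo}]\label{prop Journe}
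Consider two transverse foliations of complementary dimensions with uniformly $C^\infty$ leaves. A map that is uniformly $C^\infty$ along both is $C^\infty$.
\end{proposition}

The resulting bounds depend only on the leafwise bounds and on the geometry of the local leaves; see also \cite[Section 8]{Wi}.

We need non-stationary normal forms on $\W$, in the spirit of \cite{GK}. Since we have no narrow band condition on the spectrum, we include the construction. Fix $d$ such that $c_1^{d+1}<s_1$ and $\bar c_1^{\,d+1}<\bar s_1$ everywhere. Let $\Pd$ be the space of polynomials in one variable of degree at most $d$, and let $\equiv$ denote equality modulo $\Pd$.

\begin{proposition}\label{prop normal}
There are $C^\infty$ diffeomorphisms $\Psi_p=(z_p,y_p):\W(p)\to\RR^2$ with $\Psi_p(p)=0$, whose inverses depend continuously on $p$ in the $C^\infty$ topology on compact sets, such that:
\begin{enumerate}
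\item The level sets of $z_p$ are the leaves of $\F^s_f$, and along them $dy_p=\rho_p\,d\ell$.
\item $\Psi_{f(p)}\circ f\circ\Psi_p^{-1}(z,y)=\big(c_1(p)z,\ s_1(p)y+P_p(z)\big)$ with $P_p\in\Pd$.
\item If $q\in\W(p)$, then $\Psi_q\circ\Psi_p^{-1}(z,y)=\big(a(z-z_p(q)),\ by+Q(z)\big)$ with $a,b>0$ and $Q\in\Pd$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\omega$ be the positive unit $1$-form on the leaves of $\W$ with kernel $E^s_f$, and write $(f^n)^*\omega=\hat c_n\omega$. The forms $(f^n)^*\omega/\hat c_n(p)$ converge, in $C^\infty$ on compact subsets of $\W(p)$, to a positive multiple of $\omega$. The Jacobian of $f^n$ along $\W$ is $s_n\hat c_n$, so their differentials are $O(s_n(p))$ and the limit is closed. Let $z_p$ be its primitive vanishing at $p$, rescaled to have derivative $1$ on the positive unit vector of $E^c_f(p)$. Then $z_{f(p)}\circ f=c_1(p)z_p$, and $z_q$ is an increasing affine function of $z_p$ for $q\in\W(p)$.

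The function $\rho_p$ is $C^\infty$ on $\W(p)$. Near $p$, define $y_p^0$ by integrating $\rho_p\,d\ell$ along $\F^s_f$, starting from the geodesic of $\W(p)$ through $p$ orthogonal to $E^s_f(p)$. Then $y^0_{f(p)}\circ f-s_1(p)y_p^0$ is a smooth function of $z_p$ vanishing at $0$. Write it as $P_p+R_p$, with $P_p\in\Pd$ and $R_p(z)=O(z^{d+1})$, and put
$$y_p=y_p^0+\sum_{n\ge0}\frac{R_{f^np}(c_n(p)z_p)}{s_{n+1}(p)}.$$
Every derivative of the $n$-th term is $O(c_n^{d+1}/s_n)$, so the series converges in $C^\infty$, uniformly in $p$. Items 1 and 2 now hold near $p$. Compositions of the maps in item 2 along the orbit of $p$ attract all of $\RR^2$ to $0$. So item 2 extends $\Psi_p$ to a diffeomorphism $\W(p)\to\RR^2$, which still satisfies item 1.

Item 1 gives the formula in item 3 with $b=1/\rho_p(q)$ and some smooth $Q$. Let $Q_n$ be the corresponding function for $(f^np,f^nq)$. By item 2, $Q_n(c_n(p)z)\equiv s_n(q)Q(z)$. The derivatives of $Q_n$ near $0$ are bounded independently of $n$. Hence $Q^{(d+1)}(z)=O(c_n(p)^{d+1}/s_n(q))\to0$, and $Q\in\Pd$.
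\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Anosov}]
We treat in turn the strong stable leaves, the stable leaves and the unstable leaves.

\begin{claim}\label{claim strong}
The functions $s_1$ and $\bar s_1$ are cohomologous.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim strong}]
By Propositions \ref{prop gap} and \ref{prop singular}, it suffices to show that $W=\sum_{j\ge0}\kappa_j$ is integrable on every $s$-arc $I$ with $|I|\le\e$. The same argument will apply to $g$. Changing variables,
$$\int_I\kappa_j\,d\ell\le(\max c_1)^j\int_Is_{-j}u_{-j}\,d\ell=(\max c_1)^j\int_{f^{-j}I}\frac{d\ell}{u_j}.$$
Place points $q_i$ along $f^{-j}I$ at consecutive leaf distance $\e$, starting from an endpoint. By bounded distortion the last integral is $\lesssim\sum_i1/u_j(q_i)$.

The leaf distance between two of these points is at least $\e$ at time $0$ and at most $\e$ at time $j$. At some intermediate time it lies in $[\e\min s_1,\e]$, and then it is comparable to their distance in $\TT^3$. So there is $\delta>0$, independent of $j$, for which the Bowen balls
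$$\{q:\ d(f^kq,f^kq_i)<\delta\ \text{ for }0\le k\le j\}$$
are pairwise disjoint. By the volume lemma \cite[Chapter 4]{Bo}, their volumes are $\asymp1/u_j(q_i)$. Thus $\sum_i1/u_j(q_i)\lesssim1$, and $\int_I\kappa_j\,d\ell\lesssim(\max c_1)^j$ is summable.
\end{proof}

\begin{claim}\label{claim stable}
The maps $h$ and $h^{-1}$ are uniformly $C^\infty$ along the two-dimensional stable foliations.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim stable}]
Let $\bar\Psi$ be the charts of Proposition \ref{prop normal} for $g$. Since $h$ preserves $\F^s$, the first coordinate of $\bar\Psi_{h(p)}\circ h\circ\Psi_p^{-1}$ is a function $\zeta_p(z)$. By Proposition \ref{prop YG}, $\zeta_p(z)=D^ch(p)z+o(z)$ as $z\to0$, uniformly in $p$. Moreover
$$\zeta_p(z)=\zeta_{f^np}(c_n(p)z)/\bar c_n(p),\qquad D^ch(f^np)\,c_n(p)=\bar c_n(p)\,D^ch(p).$$
Letting $n\to\infty$ shows that $\zeta_p$ is linear. By Claim \ref{claim strong} and \eqref{eq affine}, the second coordinate has constant derivative in $y$. Thus
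$$\bar\Psi_{h(p)}\circ h\circ\Psi_p^{-1}(z,y)=\big(D^ch(p)\,z,\ D^sh(p)\,y+\varphi_p(z)\big),$$
where $\varphi_p(z)$ is continuous in $(p,z)$. It suffices to prove that $\varphi_p\in\Pd$ for all $p$.

We regard $\varphi_p$ as an element of $V=C(\RR)/\Pd$, where $C(\RR)$ has the topology of locally uniform convergence. This is a Hausdorff topological vector space, and $p\mapsto\varphi_p$ is continuous. A \textit{rescaling} of $\varphi\in V$ is an element $z\mapsto b\varphi(az)$ with $a,b>0$. Items 2 and 3 of Proposition \ref{prop normal} give
\begin{align}
\varphi_{f(p)}(c_1(p)z)&\equiv\bar s_1(p)\,\varphi_p(z),\label{eq phi f}\\
\varphi_q(az)&\equiv b\,\varphi_p(z_p(q)+z)\qquad\text{for }q\in\W(p),\label{eq phi leaf}
\end{align}
with some $a,b>0$ depending on $p,q$. If $\varphi_p\equiv0$ for one $p$, then this holds on the dense leaf $\W(p)$, and hence everywhere. Suppose, for a contradiction, that $\varphi_p\not\equiv0$ for all $p$.

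Let $o$ be a fixed point of $f$. Put $c=c_1(o)$ and $s=s_1(o)=\bar s_1(o)$, and define
$$K=\{q:\ \varphi_q(cz)\equiv s\varphi_q(z)\}.$$
This set is closed, and $o\in K$ by \eqref{eq phi f}. Its defining condition is unchanged by rescaling $\varphi_q$. Let $Y$ be the set of points whose backward orbit accumulates only on $K$. Clearly $o\in Y$, and $Y$ is saturated by $\F^u_f$.

We check that $Y$ is also saturated by $\F^s_f$. Let $q\in Y$ and $q'\in\F^s_f(q)$, and suppose $f^{-n_j}q'\to r'$ with $n_j\to\infty$. Since $z_q(q')=0$, relations \eqref{eq phi f} and \eqref{eq phi leaf} show that, up to positive factors,
$$\varphi_{f^{-m}q}(z)\equiv\varphi_q(t_mz),\qquad\varphi_{f^{-n}q'}(z)\equiv\varphi_q(t_n'z),$$
where $t_m=1/c_{-m}(q)$ and $t_n'={\rm const}/c_{-n}(q')$. Both sequences decrease to $0$, and $t_{m+1}/t_m\ge\min c_1$. So there are $m_j\to\infty$ with $t'_{n_j}/t_{m_j}\in[\min c_1,1]$. After passing to a subsequence, $f^{-m_j}q\to r\in K$ and
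$$\varphi_{f^{-n_j}q'}(z)\equiv b_j\,\varphi_{f^{-m_j}q}(a_jz),\qquad b_j>0,\quad a_j\to a>0.$$
As $\varphi_r$ and $\varphi_{r'}$ are nonzero in $V$, the numbers $b_j$ are bounded away from $0$ and $\infty$. Hence $\varphi_{r'}$ is a rescaling of $\varphi_r$, and $r'\in K$. Thus $q'\in Y$.

Accessibility now gives $Y=\TT^3$. So $K$ contains all periodic points, and $K=\TT^3$. Put $\varphi=\varphi_o$. Given $t\in\RR$, apply \eqref{eq phi leaf} to a point $q\in\W(o)$ with $z_o(q)=t$. Since $q$ and $o$ belong to $K$,
$$\varphi(t+cz)\equiv s\varphi(t+z)\equiv\varphi(ct+cz)$$
as functions of $z$. So the distribution $\varphi^{(d+1)}$ is invariant under translation by $(1-c)t$ for every $t$, and is therefore a constant. This constant is zero, because $\varphi(cz)\equiv s\varphi(z)$ and $c^{d+1}<s$. Hence $\varphi\equiv0$, a contradiction.
\end{proof}

This proves item 1. If $u_1$ and $\bar u_1$ are cohomologous, then Propositions \ref{prop dichotomy} and \ref{prop Journe} show that $h$ is a $C^\infty$ diffeomorphism. They are cohomologous when the unstable periodic data agree, by the Liv\v sic theorem. They are also cohomologous when $f$ and $g$ are volume preserving, by Proposition \ref{prop YG} and Claim \ref{claim strong}. This proves item 3. For item 2 we need one more claim.

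\begin{claim}\label{claim unstable}
If $u_m(p)<\bar u_m(p)$ for a point $p$ of period $m$, then $E^u_f$ is $C^\infty$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim unstable}]
Passing to an iterate, assume $m=1$, and write $u=u_1(p)<\bar u=\bar u_1(p)$. Take $x\ne p$ in $\F^u_\loc(p)$ and put $x_n=f^{-n}x$. Let $B$ be a small closed ball about $p$ in $\W(p)$, and let $H_n:B\to\W(x_n)$ be the local unstable holonomy. We work in affine coordinates on the torus.

The $u$-arc $[p,x_n]$ has length ${\rm const}\cdot u^{-n}(1+O(u^{-n}))$. The holonomy of $\W$, which is uniformly $C^{1+\alpha}$, maps it to $[q,H_n(q)]$. Therefore
\begin{equation}\label{eq holonomy}
u^n\big(H_n(q)-q\big)=v(q)+O(u^{-\alpha n})
\end{equation}
uniformly in $q\in B$, where $v$ is a nowhere vanishing vector field along $B$ tangent to $E^u_f$. For the same reason, the holonomy $\bar H_n=h\circ H_n\circ h^{-1}$ of $g$ moves points by $O(\bar u^{-n})$.

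Let $\Pi_n$ be the projection of $h(B)$ to $\F^{cs}_{g,\loc}(h(x_n))$ along straight lines parallel to $E^u_g(h(p))$. The maps $\Pi_n$ are bounded in every $C^r$ norm, and they also move points by $O(\bar u^{-n})$. So $\Pi_n$ and $\bar H_n$ take values in the same local leaf and are $O(\bar u^{-n})$-close. By Claim \ref{claim stable}, the maps $S_n=h^{-1}\circ\Pi_n\circ h$ are bounded in every $C^r$ norm on $B$, and $\|S_n-H_n\|_{C^0}\lesssim\bar u^{-n}$.

Put $v_n(q)=u^n(S_n(q)-q)$. By \eqref{eq holonomy},
$$\|v_n-v\|_{C^0}\lesssim u^{-\alpha n}+(u/\bar u)^n,\qquad\|v_n\|_{C^r}\le C_ru^n.$$
Proposition \ref{prop interpolation} shows that $E^u_f$ is $C^\infty$ on $B$. The leaf $\W(p)$ is dense, and the forward orbit of each of its points converges to $p$ within the leaf. By Proposition \ref{prop uniform}, $E^u_f$ is uniformly $C^\infty$ along $\W$. It is also uniformly $C^\infty$ along $\F^u_f$, so Proposition \ref{prop Journe} applies.
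\end{proof}

Suppose that $E^u_f$ is not $C^\infty$. By Claim \ref{claim unstable} and the density of periodic measures, $\int\log\bar u_1\,d\nu\le\int\log u_1\,d\nu$ for every $f$-invariant probability $\nu$. The H\"older potentials $-\log u_1$ and $-\log\bar u_1$ both have zero pressure. So the equilibrium state of the first is also an equilibrium state of the second. By \cite[Proposition 4.5]{Bo}, they differ by a coboundary plus a constant, and the constant is zero because the pressures agree. Hence $h$ is a $C^\infty$ diffeomorphism. If $E^u_g$ is not $C^\infty$, we exchange $f$ and $g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\mathcal S\subset\A$ be the set of maps whose unstable bundle is $C^\infty$. For $f\in\mathcal S$, the leaf space of the lift of $\F^u_f$ to $\RR^3$ is a smooth plane. Every lift of $f^n$, $n\ge1$, has a unique fixed point in $\RR^3$ and a unique fixed leaf. The stable eigenvalues at that point are the eigenvalues of the induced map of the plane at that leaf. So the action on the leaf space determines the center periodic data.

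\textit{The characterization.} By Theorem \ref{thm Anosov}, accessible maps outside $\mathcal S$ are center rigid. Let $f\in\mathcal S$, and let $\Phi^t$ be the unit speed flow along $\F^u_f$. Choose a small smooth function $\tau$ that vanishes at a fixed point $o$ and has nonzero derivative along $E^u_f(o)$. The map $g(q)=\Phi^{\tau(q)}(f(q))$ belongs to $\A$, has the same unstable foliation as $f$, and acts in the same way on the leaf space. So the conjugacy given by structural stability matches the center periodic data. It is not smooth, since it fixes $o$ and the unstable eigenvalue there has changed. Thus no map in $\mathcal S$ is center rigid.

If $f$ is not accessible, it has the same center periodic data as its linearization $A\in\mathcal S$ \cite{GS}, and hence as the above perturbation $g$ of $A$. The resulting conjugacies from $f$ to $A$ and to $g$ cannot both be $C^\infty$ diffeomorphisms. So $f$ is not center rigid.

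\textit{Openness and density.} Accessibility is open and dense in $\A$ by the criterion of \cite{GS}. For $E=E^u_f$ and $F=f$, the constants $C_k$ in \eqref{eq LY} are locally uniform in $f$, as the proof shows. So on $\mathcal S$ all derivatives of $E^u_f$ along $\W$ are bounded, locally uniformly in $\A$. These bounds pass to limits, and $\mathcal S$ is closed by Proposition \ref{prop Journe}.

Suppose that $\mathcal S$ has an interior point $f$. We may assume that the moduli of the eigenvalues at a fixed point $o$ satisfy no multiplicative relation. By Sternberg's theorem, $f(\zeta,t)=(\Lambda\zeta,ut)$ in a smooth chart at $o$, with $\zeta\in\RR^2$ and $\Lambda$ a diagonal contraction. On a small closed disk $D\subset\{t=0\}$ about $o$, the bundle $E^u_f$ is spanned by $(\theta(\zeta),1)$, where $\theta$ is smooth and $\theta(\zeta)=u^n\Lambda^{-n}\theta(\Lambda^n\zeta)$. The Taylor series of $\theta$ vanishes, since there are no resonances. Letting $n\to\infty$ gives $\theta=0$ on $D$. The same holds for every nearby map that agrees with $f$ near $D$. Now take a homoclinic point $q\in D$ of $o$ with $f^{-1}q\notin D$. A small perturbation supported near $f^{-1}q$ can keep the orbit of $q$ and tilt $E^u(q)$. This is a contradiction, so $\mathcal S$ is nowhere dense.

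\textit{Maps near an automorphism.} Let $f_n\in\mathcal S$ converge to an automorphism $A\in\A$. We must show that $f_n$ is not accessible for large $n$. By the uniform bounds above and Proposition \ref{prop Journe}, the bundles $E^u_{f_n}$ are bounded in every $C^k$ norm. So they converge to $E^u_A$ in $C^\infty$. Hence the return maps $R_n$ of $\F^u_{f_n}$ to a coordinate $2$-torus converge in $C^\infty$ to the return map $R$ of $\F^u_A$, which is a translation. The characteristic polynomial of $A$ is irreducible, so $1$ and the coordinates of the translation vector form a basis of a cubic field. Thus $R$ is Diophantine.

The conjugacy from $f_n$ to $A$ induces a homeomorphism of the leaf spaces, at bounded distance from the identity. It descends to a conjugacy $k_n$ from $R_n$ to $R$, so $R_n$ and $R$ have the same rotation vector. A $C^\infty$-small perturbation of a Diophantine translation with the same rotation vector is $C^\infty$ conjugate to it; see \cite{Ka}. Every homeomorphism commuting with $R$ is a translation, so $k_n$ is a $C^\infty$ diffeomorphism for large $n$. Hence $f_n$ and $A$ have the same center periodic data, and $f_n$ is not accessible by \cite{GS}.
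\end{proof}

We end with the two cases that our arguments leave open.

\begin{question}\label{question}
Is there an accessible $f\in\A$ whose unstable bundle is $C^\infty$? Is there a pair as in Theorem \ref{thm ph}, with $\lambda^c(f)<0<\lambda^c(g)$, for which $E^s_f$ and $E^u_g$ are Lipschitz?
\end{question}

\begin{remark}
By the last part of the preceding proof, a positive answer to the first question would give a $C^\infty$ foliation of $\TT^3$ that is topologically, but not smoothly, equivalent to a Diophantine linear one.
\end{remark}

\end{document}
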